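\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Cout}{C_{\mathrm{out}}}

\title{Explicit List Decoding for Insertions and Deletions\\ with Near-Optimal List Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how short the lists of an explicit capacity-achieving insertion-deletion code can be. Haeupler, Shahrasbi and Sudan showed that $\delta n$ deletions and $\gamma n$ insertions can be list-decoded efficiently at rate $1-\delta-\eps$ over a constant alphabet, with lists that grow slowly with the block length $n$. At this rate every code needs lists of size at least $\gamma/\eps$.

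We give explicit codes with lists of size $O\bigl(\frac{\gamma}{\eps}\log\frac1\eps\bigr)$ for all $\gamma\ge\eps$. The alphabet has constant size, and construction, encoding and decoding take deterministic polynomial time. The logarithm disappears when $\eps=\Omega(\gamma)$ or $\eps=\Omega(1-\delta)$. We do not know how to remove it in general.

The construction also gives explicit capacity-achieving list-recoverable codes with input lists of size $\ell$ and output lists of size $O\bigl(\frac{\ell}{\eps}\log\frac1\eps\bigr)$. The best previous explicit bound was $O\bigl(\frac{\ell}{\eps^2}\log\frac\ell\eps\bigr)$. One ingredient is an explicit subspace-evasive set with the optimal intersection size $O(r/\eps)$ for every constant dimension $r$.
\end{abstract}

\section{Introduction}

An insertion-deletion code, or insdel code, protects a message against an adversary who removes some symbols and adds others. Haeupler, Shahrasbi and Sudan~\cite{HSS} found the best rate of such codes under list decoding over large alphabets. It is $1-\delta$, where $\delta$ is the fraction of deletions, however large the fraction of insertions may be. Insertions are instead paid for in the size of the alphabet and in the length of the list. This paper determines the second price for explicit codes, up to a logarithmic factor.

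\subsection{Insdel Coding and List Decoding}

A code $C\subseteq\Sigma^n$ has rate $\frac1n\log_{|\Sigma|}|C|$. It is \emph{$(\gamma,\delta,L)$-list-decodable} if, for every string $w$, at most $L$ codewords can be turned into $w$ by at most $\delta n$ deletions and at most $\gamma n$ insertions. A list decoder receives $w$ and outputs at most $L$ codewords that include all of these.

A family of codes has infinitely many block lengths. It is \emph{explicit} if its codes can be constructed and encoded deterministically in time polynomial in $n$. All parameters other than $n$ are constants for the purpose of running times. In bounds on list and alphabet sizes, $O(\cdot)$ and $\poly(\cdot)$ hide only absolute constants. Logarithms are to base $2$.

\paragraph{Previous Work.}
Synchronization strings~\cite{HS17} give uniquely decodable insdel codes of rate $1-\delta-\gamma-\eps$. In~\cite{HSS} they are used to reduce insdel list decoding to \emph{list recovery}, where the decoder is given $\ell$ candidates for each position. With the codes of~\cite{HRW}, this gives rate $1-\delta-\eps$ and a list size that grows as a function of $\log^*n$. Later work studied faster decoding~\cite{HRS}, random codes~\cite{LTX}, and fixed alphabets~\cite{GHS,HS22,CDR}.

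Through this reduction, progress on list recovery carries over to insdel codes. At rate $R$ and error fraction $1-R-\eps$, constant output lists were obtained in~\cite{KRSW,GR22}, and the bound $(\ell/(R+\eps))^{O(1+R/\eps)}$ in~\cite{BCDZ,GGH}. Random codes achieve $O(\ell/\eps)$, but linear and additive codes need $\ell^{\Omega(R/\eps)}$~\cite{CZ,LMS,LS}. The same barrier holds for the standard use of the Alon--Edmonds--Luby (AEL) construction~\cite{AEL}, as shown in~\cite{BCPZ}.

The closest work to ours is by Brakensiek, Chen, Cheraghchi, Goyal, Guruswami, Putterman and Zhang~\cite{BCC}, who recently passed this barrier with new explicit subspace-evasive sets. Their best list size is $O\bigl(\frac{\ell}{\eps^2}\log\frac\ell\eps\bigr)$, over an alphabet that is either polynomial in $n$ or doubly exponential in $\ell^2/\eps^2$. To our knowledge this is the best previous explicit bound. The reduction of~\cite{HSS} has $\ell=\Theta((1+\gamma)/\eps)$, so as a black box it gives insdel codes with lists of size $\tilde O((1+\gamma)/\eps^3)$.

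\subsection{Our Results}

\subsubsection{List Size at Capacity}

\begin{theorem}\label{thm:main}
Let $0\le\delta<1$, $\gamma>0$ and $0<\eps\le\min\{\gamma,1-\delta\}$. There is an explicit family of $(\gamma,\delta,L)$-list-decodable insdel codes of rate at least $1-\delta-\eps$, over an alphabet of size $\exp(\poly((1+\gamma)/\eps))$, with
\[
L=O\left(\frac{\gamma}{\eps}\,\log\frac{2\min\{\gamma,\,1-\delta\}}{\eps}\right).
\]
The codes can be list-decoded in deterministic polynomial time.
\end{theorem}

If $\gamma<\eps$, applying the theorem with $\gamma=\eps$ gives $L=O(1)$.

\subsubsection{Rate versus List Size}

The next theorem is the benchmark for Theorem~\ref{thm:main}. It is the insdel counterpart of the generalized Singleton bound for list recovery in~\cite{BCPZ}. The upper bound for $L=1$ appears in~\cite{HSS}.

\begin{theorem}\label{thm:singleton}
Every family of $(\gamma,\delta,L)$-list-decodable codes has rate at most $\max\{0,1-\delta-\gamma/L\}+o(1)$. Conversely, every smaller rate is achieved by a family of such codes, not necessarily explicit, over a large enough constant alphabet.
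\end{theorem}

Thus rate $1-\delta-\eps>0$ forces $L\ge\gamma/\eps$. The list size in Theorem~\ref{thm:main} is optimal up to an absolute constant when $\eps=\Omega(\gamma)$ or $\eps=\Omega(1-\delta)$. In all cases it is within a factor $O(\log(2/\eps))$ of optimal, independently of $\gamma$.

The ideal result would be an explicit code with $L=O(\gamma/\eps)$ throughout, and we do not prove this. Remark~\ref{rem:log} explains where the logarithm enters. We also do not reach the alphabet size lower bound of~\cite{HSS}, whose exponent is linear in $1/\eps$.

\subsubsection{List Recovery and Subspace-Evasive Sets}

The improvement is new for ordinary list recovery as well (see Section~\ref{sec:lr} for the definition).

\begin{corollary}\label{cor:lr}
Let $R,\eps>0$ with $R+\eps\le1$, and let $\ell\ge1$. There is an explicit family of codes of rate at least $R$, over an alphabet of size $\exp(\poly(\ell/\eps))$, that is $(1-R-\eps,\ell,L)$-list-recoverable in deterministic polynomial time with $L=O\bigl(\frac\ell\eps\log(2+\frac R\eps)\bigr)$.
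\end{corollary}

We also need the following. For a set $S$ of vectors, $\dim S$ denotes the dimension of its affine span.

\begin{theorem}\label{thm:evasive}
Fix a prime power $q$ and integers $a,k\ge1$. For all sufficiently large $\nu$ there is a map $P:\F_q^{a\nu}\to\F_q^{\nu}$, computable in deterministic time $\poly(\nu)$, such that every nonempty set $S$ of at most $k$ points on the graph of $P$ satisfies $|S|\le(a+1)(\dim S+1)$.
\end{theorem}

Take $a=\lceil1/\eps\rceil$ and $k=(a+1)(r+1)+1$. The graph then has rate at least $1-\eps$ and meets every $r$-dimensional affine subspace in $O(r/\eps)$ points. For constant $q,r,\eps$ this matches the probabilistic bound and answers a question of~\cite{BCC}, where the bound is $O(\min\{r\log(r/\eps),r^2\}/\eps)$.

\subsubsection{Techniques}

The route of~\cite{BCC} has two steps and loses $1/\eps$ in each. The list lies in a space of dimension $O(\ell/\eps)$, and an evasive set meets this space in roughly $1/\eps$ times as many points. Even an optimal evasive set therefore gives only $O(\ell/\eps^2)$. We count the candidates in one step.

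As in~\cite{AEL}, constant-size blocks are encoded with an inner code, whose symbols are dispersed by an expander. Our blocks are matrices, and the inner code acts on columns. Linear combinations of the columns of a block, which we call \emph{pieces}, are again inner codewords. So the differences between candidates on a piece can be described with $O(\gamma)$ symbols per symbol of the piece, however many candidates there are.

A \emph{checker} collects pieces from many blocks and stores a nonlinear function of them. Suppose the pieces have total length $K$ times the message length and the checks cost $\eps$ in rate. Then a typical checker cannot see more than $O(K\gamma/\eps)$ distinct candidates. It remains to make many checkers distinguish a constant fraction of the candidates. We show that $K=O(\log(1/\eps))$ suffices when the messages come from an evasive set.

Applying a small nonlinear function to the symbols of a subspace-design code is an idea of~\cite{BCC}. The lifting of subspace designs through a sampler follows~\cite{GGH}, and the use of Brascamp--Lieb inequalities follows~\cite{BCDZ}. The main new ingredients are the use of pieces that remain inner codewords, and Lemma~\ref{lem:projection}.

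\section{Definitions and Preliminaries}

\subsection{Synchronization Strings}

A string $S$ of length $n$ is \emph{$\eta$-self-matching} if the following holds. Whenever $i_1<\dots<i_m$ and $j_1<\dots<j_m$ satisfy $S[i_u]=S[j_u]$ and $i_u\ne j_u$ for all $u$, we have $m\le\eta n$. To \emph{index} a word $x$ with $S$ is to replace each $x_p$ by $(x_p,S[p])$. We need only one fact about synchronization strings.

\begin{theorem}[\cite{HS17,HS18}]\label{thm:sync}
For every $\eta>0$, $\eta$-self-matching strings of every length over an alphabet of size $\poly(1/\eta)$ can be constructed in deterministic polynomial time.
\end{theorem}

\subsection{List Recoverable Codes}\label{sec:lr}

An \emph{$\ell$-list word} of length $n$ is a sequence $T=(T_1,\dots,T_n)$ of subsets of the alphabet, each of size at most $\ell$. A code is \emph{$(\delta,\ell,L)$-list-recoverable} if, for every such $T$, at most $L$ codewords $x$ have $x_p\notin T_p$ for at most $\delta n$ positions $p$. We use a finer notion that also counts the wrong entries of the lists.

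\begin{definition}
A word $x$ is \emph{$(\gamma,\delta)$-consistent} with $T$ if
\[
|\{p: x_p\notin T_p\}|\le\delta n\qquad\text{and}\qquad\sum_p|T_p\setminus\{x_p\}|\le\gamma n .
\]
\end{definition}

Applying a function at each position, both to $x_p$ and to the elements of $T_p$, preserves consistency. Our outer code is the following one of Hemenway, Ron-Zewi and Wootters.

\begin{theorem}[{\cite[Theorem A.1]{HRW}}]\label{thm:outer}
There is an absolute constant $c_0$ with the following property. Let $0<\eta<1/2$ and $\ell\ge2$, and let $Q\ge\ell^{c_0/\eta}$ be an even power of a prime. For all sufficiently large $n$ there is an explicit linear code in $\F_Q^n$ of rate at least $1-\eta$ and relative distance at least $\eta^2/c_0$ that is $(\eta^2/c_0,\ell,n^{o(1)})$-list-recoverable in deterministic polynomial time.
\end{theorem}

\subsection{Expanders and Subspace Designs}

For every $\lambda>0$ there is $D=\poly(1/\lambda)$ such that, for all large $n$, one can construct in deterministic polynomial time a $D$-regular graph on $[n]$ whose nontrivial normalized eigenvalues have absolute value at most $\lambda$~\cite{Alon}. Chebyshev's inequality gives the following.

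\begin{lemma}\label{lem:spectral}
Let $f:[n]\to[0,\ell]$ and $\eta>0$. In such a graph, the average of $f$ over the neighbors of $b$ is at most $\E f+\eta$ for all but a $(\lambda\ell/\eta)^2$ fraction of the vertices $b$.
\end{lemma}

The next lemma is the Chernoff bound for expander walks~\cite{Gillman,Healy}. Here $b$ ranges over the $t$-vertex walks in a $c_1$-regular expander on $[J]$, and $\pi_i(b)$ is the $i$th vertex of $b$.

\begin{lemma}\label{lem:walk}
There is an absolute integer constant $c_1$ with the following property. Let $0<\theta,\zeta<1$ and $t\ge c_1\theta^{-2}\log(2/\zeta)$. Let $J$ be large and $n=Jc_1^{t-1}$. There are explicit maps $\pi_1,\dots,\pi_t:[n]\to[J]$, each $c_1^{t-1}$-to-one, such that for every $f:[J]\to[0,1]$, all but a $\zeta$ fraction of the $b\in[n]$ satisfy $\E f\le\frac1t\sum_if(\pi_i(b))+\theta$.
\end{lemma}

Finally, view a row vector in $\F_q^d$ as a polynomial of degree less than $d$, and let $\omega$ generate $\F_q^*$. For $i\in[t]$, let $A_i$ be the $d\times s$ matrix that evaluates this polynomial at $\omega^{(i-1)s},\dots,\omega^{is-1}$. Write $\ker A_i=\{y:yA_i=0\}$.

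\begin{theorem}[Guruswami and Kopparty~\cite{GK}]\label{thm:GK}
Let $s\le d<q$ and $ts<q$. Every subspace $W\subseteq\F_q^d$ of dimension $r\le s$ satisfies $\sum_{i=1}^t\dim(W\cap\ker A_i)\le\frac{(d-1)r}{s-r+1}$.
\end{theorem}

\section{List Decoding for Insertions and Deletions}

We derive Theorem~\ref{thm:main} from the following theorem, which is proved in Section~\ref{sec:code}. Its list size depends on the total number of wrong entries and not on $\ell$.

\begin{theorem}\label{thm:recovery}
Let $0\le\delta<1$, $0<\eps\le\min\{\gamma,1-\delta\}$, $\ell\ge1$ and $q_0\ge2$. There is an explicit family of codes of rate at least $1-\delta-\eps$ in which at most
\[
O\left(\frac{\gamma}{\eps}\,\log\frac{2\min\{\gamma,\,1-\delta\}}{\eps}\right)
\]
codewords are $(\gamma,\delta)$-consistent with any $\ell$-list word. These codewords can be found in deterministic polynomial time. The alphabet size is between $q_0$ and $\exp(\poly(\ell,\gamma,1/\eps,\log q_0))$.
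\end{theorem}

The reduction is the one in~\cite[Section 3]{HSS}. We repeat its proof because we also need to count the wrong entries.

\begin{lemma}\label{lem:index}
Let $0<\eta<1$ and $\ell=\lceil2(1+\gamma)/\eta\rceil$, and let $S$ be $\frac{\eta}{2\ell}$-self-matching. From a string $w$ one can compute in polynomial time an $\ell$-list word $T$ with the following property. If $x$, indexed with $S$, can be turned into $w$ by at most $\delta n$ deletions and $\gamma n$ insertions, then $x$ is $(\gamma+\eta,\delta+\eta)$-consistent with $T$.
\end{lemma}

\begin{proof}
Run $\ell$ rounds. In each, find a longest common subsequence of $S$ and the index part of the symbols of $w$ that are still unmatched. When a symbol is matched to position $p$, put its data part in $T_p$. Each list gains at most one entry per round.

Fix $x$ and the edits that produce $w$. Call a surviving symbol of $x$ \emph{lost} if it is not matched to its original position. The surviving symbols that are never matched form a common subsequence that is available in every round. Hence there are at most $|w|/\ell\le\eta n/2$ of them. In any one round, the surviving symbols matched to wrong positions give a self-matching of $S$, so there are at most $\eta n/(2\ell)$ of them. In total, at most $\eta n$ symbols are lost.

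If $x_p\notin T_p$, then $x_p$ was deleted or lost. Each entry of a set $T_p\setminus\{x_p\}$ comes from its own symbol of $w$, which was inserted or lost.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
Let $\eta=\eps/4$, and take $\ell$ and $S$ from Lemma~\ref{lem:index} and Theorem~\ref{thm:sync}. Let $\Gamma$ be the alphabet of $S$. Apply Theorem~\ref{thm:recovery} with $(\gamma+\eta,\delta+\eta,\eta)$ in place of $(\gamma,\delta,\eps)$ and with $q_0=|\Gamma|^{2/\eps}$. The resulting code has rate at least $1-\delta-\eps/2$, and indexing it with $S$ costs at most $\eps/2$ in rate. The decoder computes $T$ and outputs the codewords consistent with it. The bounds on list and alphabet size follow since $\gamma+\eta\le2\gamma$.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor:lr}]
Apply Theorem~\ref{thm:recovery} with $\delta=1-R-\eps$ and $\gamma=\ell$. The second condition in the definition of consistency then always holds.
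\end{proof}

\section{Subspace-Evasive Sets and Their Projections}

\subsection{An Explicit Evasive Set (Theorem~\ref{thm:evasive})}

Graphs of random polynomials are known to be evasive~\cite{GW,ST}. We use a constant number of variables over a large extension field. The bad polynomials then lie on a hypersurface of constant degree, which a Kronecker substitution avoids.

\begin{proof}[Proof of Theorem~\ref{thm:evasive}]
Let $\mathbb K$ be the algebraic closure of $\F_q$. Identify the polynomials over $\mathbb K$ in $a$ variables of degree less than $k$ with $\mathbb K^B$, where $B$ depends only on $a$ and $k$. Call such a polynomial $P$ \emph{bad} if its graph in $\mathbb K^{a+1}$ contains $m\le k$ distinct points whose $\F_q$-affine span has dimension $r$, where $m>(a+1)(r+1)$. These points have the form
\[
x_i=z_0+\sum_{j=1}^r\beta_{ij}z_j\qquad(1\le i\le m),
\]
with $\beta_{ij}\in\F_q$ and $z_0,\dots,z_r\in\mathbb K^{a+1}$. There are finitely many choices of $(m,r,\beta)$. Fix one.

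Consider the pairs $(z,P)$ for which the $x_i$ are distinct and lie on the graph of $P$. The first $a$ coordinates of the $x_i$ then form $m$ distinct points, and polynomials of degree less than $k$ take arbitrary values on $m\le k$ points. So for each $z$, the set of valid $P$ is empty or is an affine space of dimension $B-m$. The pairs therefore form a constructible set of dimension at most $(a+1)(r+1)+B-m<B$. Its projection to $\mathbb K^B$ lies in a hypersurface.

Multiply the equations of these finitely many hypersurfaces, and multiply the result by its Galois conjugates. We obtain a nonzero $F\in\F_q[Y_0,\dots,Y_{B-1}]$ that vanishes on every bad $P$ and does not depend on $\nu$.

Construct $\F_{q^\nu}=\F_q(\theta)$ in deterministic polynomial time~\cite{Shoup}, and let $M=\lfloor\nu^{1/B}\rfloor$. Let $P$ have the coefficients $\theta^{M^i}$ for $0\le i<B$. For large $\nu$ we have $M>\deg F$. Then $F(Y,Y^M,\dots,Y^{M^{B-1}})$ is a nonzero polynomial over $\F_q$ of degree less than $M^B\le\nu$, so it does not vanish at $\theta$. Hence $P$ is not bad, and its restriction to $\F_{q^\nu}^a\cong\F_q^{a\nu}$ is the required map.
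\end{proof}

\subsection{Projections of Evasive Sets}

Let $V$ be a finite-dimensional space over a finite field. A random subspace $U\subseteq V$ is \emph{$\rho$-spread} if $\E\dim(U\cap W)\le\rho\dim W$ for every subspace $W\subseteq V$. A point of a set $S$ is \emph{alone in $S$} if its coset of $U$ contains no other point of $S$.

The first lemma is a case of the discrete Brascamp--Lieb inequality~\cite{CDKSY,BCDZ}. We include a proof for completeness.

\begin{lemma}\label{lem:BL}
If $U$ is $\rho$-spread and $\Phi\subseteq V$ is nonempty, then the expected fraction of points of $\Phi$ that are not alone in $\Phi$ is at most $\rho\log|\Phi|$.
\end{lemma}

\begin{proof}
Let $X$ be uniform on $\Phi$. For a subspace $W$, let $\phi(W)$ be the entropy of $X$ conditioned on the coset $X+W$. The fraction in question is at most $\phi(U)$. The function $\phi$ is monotone, with $\phi(0)=0$ and $\phi(V)=\log|\Phi|$. Submodularity of entropy gives $\phi(A)+\phi(B)\le\phi(A+B)+\phi(A\cap B)$.

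Build a chain $0=W_0\subsetneq\dots\subsetneq W_m=V$ by choosing each $W_i$ to maximize
\[
\sigma_i=\frac{\phi(W_i)-\phi(W_{i-1})}{\dim W_i-\dim W_{i-1}} .
\]
Then $\sigma_1\ge\dots\ge\sigma_m\ge\sigma_{m+1}:=0$, and
\[
\phi(U\cap W_i)-\phi(U\cap W_{i-1})\le\phi\bigl((U\cap W_i)+W_{i-1}\bigr)-\phi(W_{i-1})\le\sigma_i\bigl(\dim(U\cap W_i)-\dim(U\cap W_{i-1})\bigr).
\]
Summing over $i$ gives $\phi(U)\le\sum_i(\sigma_i-\sigma_{i+1})\dim(U\cap W_i)$. Hence
\[
\E\phi(U)\le\rho\sum_i(\sigma_i-\sigma_{i+1})\dim W_i=\rho\,\phi(V).\qedhere
\]
\end{proof}

For an evasive set, the size of the set can be replaced by the ratio of size to dimension. This is why the logarithm in Theorem~\ref{thm:main} does not grow with $\gamma$.

\begin{lemma}\label{lem:projection}
Let $S\subseteq V$ and $\Lambda\ge1$. Suppose that $|S'|\le\Lambda\dim S'$ for every $S'\subseteq S$ with $|S'|\ge2$. If $U$ is $\rho$-spread with $\rho\le1/(56\log(16\Lambda))$, then $S$ meets at least $|S|/2$ cosets of $U$ in expectation.
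\end{lemma}

\begin{proof}
It suffices to show that every nonempty $S'\subseteq S$ has a point that is alone in $S'$ with probability at least $1/2$. Removing that point lowers the expected number of cosets by at least $1/2$, and the lemma follows by induction.

Suppose $S'$ has no such point. Then $r=\dim S'\ge1$. After a translation, replace $V$ by the span of $S'$ and $U$ by its intersection with that span. Let $m=\lceil6\log(16\Lambda)\rceil$, so that $m\rho\le1/8$ and $\rho\log(2\Lambda)\le1/4$. Let $U_1,\dots,U_m$ be independent copies of $U$, and put $W_i=U_1+\dots+U_i$. Then $\E\dim W_m\le r/8$.

Fix $x\in S'$ and let $\Phi_i=S'\cap(x+W_i)$. We show that $\Phi_m$ is usually large. Condition on $U_1,\dots,U_i$ and suppose that $|\Phi_i|\le2\Lambda$. Let $\theta$ be the fraction of points of $\Phi_i$ that, with respect to $U_{i+1}$, are alone in $\Phi_i$ but not alone in $S'$. By Lemma~\ref{lem:BL}, $\E\theta\ge\frac12-\frac14=\frac14$. These points lie in distinct cosets of $U_{i+1}$, and each of these cosets contains a point of $\Phi_{i+1}\setminus\Phi_i$. So $|\Phi_{i+1}|\ge(1+\theta)|\Phi_i|$.

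Put $Z_i=1/|\Phi_i|$ if $|\Phi_i|\le2\Lambda$, and $Z_i=0$ otherwise. Since $1/(1+\theta)\le1-\theta/2$, we get $\E Z_{i+1}\le\frac78\E Z_i$. As $Z_0=1$ and $(7/8)^6<1/2$,
\[
\Pr\bigl[|\Phi_m|\le2\Lambda\bigr]\le2\Lambda(7/8)^m\le1/8 .
\]

Now take $r+1$ affinely independent points of $S'$. They meet at least $r+1-\dim W_m$ cosets of $W_m$. In expectation, at most $(r+1)/8$ of them lie in a coset with at most $2\Lambda$ points of $S'$. So the expected number of cosets with more than $2\Lambda$ points of $S'$ is at least $r+1-\frac r8-\frac{r+1}8>\frac{3r}4$. Thus $|S'|>\Lambda r$, a contradiction.
\end{proof}

\section{The List Recoverable Code (Theorem~\ref{thm:recovery})}\label{sec:code}

\subsection{Local Checks}

Two lemmas supply the function that the checkers compute. Let $\Xi$ be a finite abelian group and $C\subseteq\Xi^D$ a subgroup. Given $\ell$ and $N\ge2$, call a tuple $(x_1-x_0,\dots,x_{N-1}-x_0)$ \emph{$(\gamma,\delta)$-admissible} if $x_0,\dots,x_{N-1}\in C$ are all $(\gamma,\delta)$-consistent with one $\ell$-list word.

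\begin{lemma}\label{lem:count}
If $C$ has Hamming distance greater than $\delta D$, then there are at most $(\ell+2)^{ND}|\Xi|^{\gamma D}$ tuples that are $(\gamma,\delta)$-admissible.
\end{lemma}

\begin{proof}
Translate the words and the lists so that $x_0=0$. The sets $T_e\setminus\{0\}$ have total size at most $\gamma D$, so there are at most $(\ell+1)^D|\Xi|^{\gamma D}$ choices for them. For each $i\ge1$ and each position $e$, record whether the $e$th symbol of $x_i$ is zero, is a specified element of $T_e\setminus\{0\}$, or is neither. There are at most $\ell+2$ options. The last occurs in at most $\delta D$ positions, so the record determines $x_i$.
\end{proof}

\begin{lemma}\label{lem:LLL}
Let $G_1,G_2$ be finite abelian groups, and let $\cD\subseteq(G_1\times G_2)^{N-1}$ satisfy $3N^2|\cD|\le|G_2|^{N-1}$. Then there is a function $g:G_1\to G_2$ whose graph contains no $N$ distinct points $x_0,\dots,x_{N-1}$ with $(x_1-x_0,\dots,x_{N-1}-x_0)\in\cD$.
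\end{lemma}

\begin{proof}
Choose $g$ uniformly at random. Let $v\in G_1$, and let $((v_i,z_i))_{i=1}^{N-1}\in\cD$ have distinct nonzero $v_i$. Consider the event that $g(v+v_i)-g(v)=z_i$ for all $i$. It has probability $|G_2|^{-(N-1)}$ and involves $N$ values of $g$. Each value of $g$ is involved in at most $N|\cD|$ such events. By the Lov\'asz local lemma~\cite{AS}, some $g$ avoids them all.
\end{proof}

\subsection{Construction}

\paragraph{Parameters.}
Put $\alpha=1-\delta$, $\xi=\eps/\alpha\le1$, $\eta=\eps/4$ and $\mu=\min\{\alpha,\gamma\}/\eps\ge1$. Set
\[
K=\lceil5000\log(2\mu)\rceil,\qquad N=\lceil50K\gamma/\eps\rceil+1,\qquad k=4N,\qquad s'=2k,\qquad s=s'\lceil4K/\xi\rceil .
\]
We will show that fewer than $k$ codewords are consistent with any $\ell$-list word. The remaining parameters are chosen in the following order.

Let $\kappa=(\xi/4)^2/c_0$. Choose $\lambda$ so that $\beta=(\lambda\ell/\eta)^2$ satisfies
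\begin{equation}\label{eq:beta}
2\beta\le\kappa\qquad\text{and}\qquad 2k\beta\le\gamma/(4N).
\end{equation}
Let $D$ be the degree of the corresponding expanders, and let $D'=\lceil(\alpha-\eta)D\rceil\ge\frac34\alpha D$.

For a field size $q$, let $t$ be the least multiple of $K$ to which Lemma~\ref{lem:walk} applies with $\theta=1/K$ and $\zeta=\kappa q^{-k^2}/2$. Note that $t$ grows only logarithmically with $q$. Let $q$ be the least power of $4$ with
\begin{equation}\label{eq:q}
q>\max\{q_0,D,ts\},\qquad q^\gamma\ge6N^2(\ell+2)^N,\qquad q\ge(\ell+1)^{6c_0/\eps}.
\end{equation}
Put $\F=\F_q$, $d=ts/K$ and $h=tc_1^{t-1}$. Each of $D$, $d$, $t$, $s'$ and $\log q$ is at most $\poly(\ell,\gamma,1/\eps,\log q_0)$. The block length is $n=Jc_1^{t-1}$, for any sufficiently large $J$.

\paragraph{Components.}
Let $G\in\F^{D\times D'}$ generate a Reed--Solomon code. For any $w$, the matrices $GM$ with $M\in\F^{D'\times w}$ form an additive code of length $D$ whose symbols are rows. Its distance is $D-D'+1>(\delta+\eta)D$. We call it the \emph{inner code of width $w$}.

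Let $\Cout$ be the code of Theorem~\ref{thm:outer} with $Q=q^{D'd}$, rate at least $1-\xi/4$, and input lists of size $(\ell+1)^D$. The last condition in~\eqref{eq:q} ensures that $Q$ is large enough. This code has relative distance at least $\kappa$ and is list-recoverable from a $\kappa$ fraction of errors. We view it as an $\F$-linear space of words $Y=(Y_1,\dots,Y_n)$ with \emph{blocks} $Y_b\in\F^{D'\times d}$.

Take $A_1,\dots,A_t$ from Theorem~\ref{thm:GK} and $\pi_1,\dots,\pi_t$ from Lemma~\ref{lem:walk}. The \emph{pieces} of block $b$ are the matrices $Y_bA_i$. The elements $j\in[J]$ are the \emph{checkers}. Checker $j$ owns the $h$ pairs $(b,i)$ with $\pi_i(b)=j$, listed in a fixed order. Its \emph{view} is the linear function
\[
v_j(Y)=(Y_bA_i)_{(b,i):\,\pi_i(b)=j}\ \in\ G_1:=(\F^{D'\times s})^h .
\]

Let $G_2=(\F^{D'\times s'})^h$. An element of $G_1\times G_2$ has $h$ components in $\F^{D'\times(s+s')}$. After multiplication by $G$, each is a word of the inner code of width $s+s'$. Let $\cD\subseteq(G_1\times G_2)^{N-1}$ consist of the tuples that are $(2\gamma,\delta+\eta)$-admissible for this code in all but at most $\gamma h/N$ of the $h$ components.

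We check that Lemma~\ref{lem:LLL} applies. There are at most $2^h$ choices for the set of exceptional components. Since $s+s'\le2s$, each of them takes at most $q^{2sDN}$ values. Lemma~\ref{lem:count} bounds the others. Using~\eqref{eq:q},
\[
3N^2|\cD|\le3N^2\cdot2^h\cdot q^{2\gamma sDh}\cdot\bigl((\ell+2)^{ND}q^{4\gamma sD}\bigr)^h\le q^{7\gamma sDh}.
\]
Moreover $s\le5K\alpha s'/\eps$, so
\[
7\gamma sD\le35\,\frac{K\gamma}{\eps}\,\alpha Ds'\le(N-1)D's' .
\]
Hence $3N^2|\cD|\le|G_2|^{N-1}$. Let $g:G_1\to G_2$ be a function as in Lemma~\ref{lem:LLL}. Its size does not depend on $n$, so we find it by exhaustive search.

\paragraph{Encoding.}
Let $m$ be the dimension of $\Cout$ over $\F$. Put $a=\lceil8/\xi\rceil-1$ and $\nu=\lfloor m/(a+1)\rfloor$, and take $P$ from Theorem~\ref{thm:evasive} with our $q$, $a$ and $k$. A message $u\in\F^{a\nu}$ is encoded as follows.
\begin{enumerate}
\item Pad $(u,P(u))$ with zeros to length $m$, and encode it linearly as $Y\in\Cout$.
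\item For each checker $j$, compute $g(v_j(Y))$. This assigns a matrix $Z_{b,i}\in\F^{D'\times s'}$ to each pair $(b,i)$ that $j$ owns.
\item For each block $b$, form $X_b=G\,[\,Y_b\mid Z_{b,1}\mid\dots\mid Z_{b,t}\,]\in\F^{D\times(d+ts')}$.
\item In the $D$-regular expander on $[n]$, send row $e$ of $X_b$ to the $e$th neighbor of $b$. The codeword symbol at position $p$ is the tuple of the $D$ rows sent to $p$.
\end{enumerate}

The encoding is injective and takes polynomial time. The alphabet has size $q^{D(d+ts')}$, as required. We have $ts'/d=Ks'/s\le\xi/4$, and $a\nu\ge(1-\xi/4)m$ for large $n$. So the rate is
\[
\frac{a\nu}{m}\cdot\frac{m}{nD'd}\cdot\frac{d}{d+ts'}\cdot\frac{D'}{D}\ \ge\ (1-\xi/4)^4\alpha\ \ge\ 1-\delta-\eps .
\]

\subsection{List Size}

We first show that the checkers' views form a subspace design.

\begin{lemma}\label{lem:design}
Let $U_j=\ker v_j$. For every $\F$-subspace $W\subseteq\Cout$ of dimension at most $k$, we have $\E_j\dim(W\cap U_j)\le\frac3K\dim W$.
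\end{lemma}

\begin{proof}
We use induction on $\dim W$, the case $W=0$ being trivial. For each proper subspace $W'\subsetneq W$, define
\[
f_{W'}(j)=\frac{\dim(W\cap U_j)-\dim(W'\cap U_j)}{\dim W-\dim W'}\in[0,1].
\]
There are at most $q^{k^2}$ such functions. So all but a $\kappa/2$ fraction of the blocks satisfy the conclusion of Lemma~\ref{lem:walk} for all of them. By the distance of $\Cout$, at least a $\kappa$ fraction of the blocks are not identically zero on $W$. Fix a block $b$ with both properties.

Some row of $Y_b$ defines a nonzero linear map $\psi:W\to\F^d$. Let $W'=\ker\psi$, so that $f_{W'}(j)=\dim\psi(W\cap U_j)/\dim\psi(W)$. If $j=\pi_i(b)$, then $\psi(W\cap U_j)\subseteq\psi(W)\cap\ker A_i$. Since $\dim\psi(W)\le k\le s/2$, Theorem~\ref{thm:GK} gives
\[
\frac1t\sum_if_{W'}(\pi_i(b))\le\frac{2d}{ts}=\frac2K .
\]
Hence $\E_jf_{W'}(j)\le3/K$. Adding the induction hypothesis for $W'$ completes the proof.
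\end{proof}

\begin{lemma}\label{lem:separate}
Let $S\subseteq\Cout$ be the set of outer words of $k$ distinct messages. Then $|v_j(S)|\ge N$ for at least one third of the checkers $j$.
\end{lemma}

\begin{proof}
Step 1 applies an injective linear map to points on the graph of $P$. So every $S'\subseteq S$ with $|S'|\ge2$ satisfies $|S'|\le\min\{k,2(a+1)\}\dim S'$. We have $k\le208K\gamma/\eps$ and $2(a+1)\le18\alpha/\eps$, so the minimum is at most $\Lambda:=208K\mu$.

Since $K\ge5000\log(2\mu)$, both $168\log K$ and $168\log(3328\mu)$ are at most $K/2$. Therefore $3/K\le1/(56\log(16\Lambda))$.

Translate $S$ so that it contains $0$, and let $V$ be its span. By Lemma~\ref{lem:design}, $V\cap U_j$ is $\frac3K$-spread for uniform $j$. Lemma~\ref{lem:projection} gives $\E_j|v_j(S)|\ge k/2$. As $|v_j(S)|\le k$ always, at least one third of the checkers have $|v_j(S)|\ge k/4=N$.
\end{proof}

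\begin{proof}[\bf Proof of Theorem~\ref{thm:recovery}]
Fix an $\ell$-list word $T$, and let $x$ be a codeword that is $(\gamma,\delta)$-consistent with it. Call a block $b$ \emph{good for $x$} if the restriction of $x$ to the $D$ neighbors of $b$ is $(2\gamma,\delta+\eta)$-consistent with the restriction of $T$. Apply Lemma~\ref{lem:spectral} to the indicator of $x_p\notin T_p$ and to $p\mapsto|T_p\setminus\{x_p\}|$. Since $\eta\le\gamma$, all but a $2\beta$ fraction of the blocks are good for $x$.

\emph{List size.} Suppose that $k$ distinct codewords are consistent with $T$. Call a block \emph{bad} if it fails to be good for one of them. By~\eqref{eq:beta}, at most a $\gamma/(4N)$ fraction of the blocks are bad. By Markov's inequality, at most a quarter of the checkers own more than $\gamma h/N$ pairs $(b,i)$ with $b$ bad.

By Lemma~\ref{lem:separate}, some checker $j$ owns at most $\gamma h/N$ such pairs and has distinct views on $N$ of the codewords. These codewords give $N$ distinct points $(v_j(Y),g(v_j(Y)))$ on the graph of $g$. We claim that their tuple of differences lies in $\cD$.

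Let $j$ own $(b,i)$, where $b$ is not bad. The corresponding component of such a point is the inner codeword
\[
G\,[\,Y_bA_i\mid Z_{b,i}\,].
\]
Its $e$th row is a fixed linear function of the $e$th row of $X_b$. It is therefore a fixed function of the codeword symbol at the $e$th neighbor of $b$. Apply the same function to the list at that neighbor. This produces one $\ell$-list word with which all $N$ inner codewords are $(2\gamma,\delta+\eta)$-consistent. So the component is admissible, which proves the claim.

The claim contradicts the choice of $g$. Hence at most $k-1=O\bigl(\frac\gamma\eps\log(2\mu)\bigr)$ codewords are consistent with $T$.

\emph{Decoding.} For each block $b$, the lists at its neighbors give at most $\ell$ candidates for each row of $X_b$. Enumerate the words of the inner code of width $d+ts'$ that miss these candidates in at most $(\delta+\eta)D$ rows. Such a word is determined by specifying a candidate or a miss for each row, so there are at most $(\ell+1)^D$ of them. They give at most $(\ell+1)^D$ candidates for $Y_b$.

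For every consistent codeword, the correct $Y_b$ is found in all but a $2\beta\le\kappa$ fraction of the blocks. Run the list recovery algorithm of $\Cout$ on these candidates. For each word that it returns, invert the linear encoder, read off $u$, and re-encode $u$. Keep the result if it is consistent with $T$. This finds all consistent codewords in deterministic polynomial time.
\end{proof}

\begin{remark}\label{rem:log}
The only loss beyond a constant factor is $K$. The views have total length $K$ times that of the outer word, so a difference vector can vanish on about a $1/K$ fraction of them. A set of $2^m$ points spanned by $m$ such directions can shrink by a factor of about $2^{m/K}$ in a typical view, and evasiveness only bounds $m$ by about $\log(1/\eps)$. This explains our choice of $K$. It is not a lower bound for explicit codes.
\end{remark}

\section{Bounds on the Rate for a Given List Size (Theorem~\ref{thm:singleton})}

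\subsection{Upper Bound}

\begin{proof}[Proof of the first part of Theorem~\ref{thm:singleton}]
Let $n'=n-\lfloor\delta n\rfloor$ and $m=\max\{0,n'-\lfloor\gamma n/L\rfloor\}$. Suppose that $|C|>L|\Sigma|^m$. Then there are $L+1$ codewords $x_0,\dots,x_L$ with a common prefix $u$ of length $m$. Write the first $n'$ symbols of $x_i$ as $uv_i$, and let $w=uv_0v_1\cdots v_L$.

We obtain $w$ from $x_i$ by deleting its last $\lfloor\delta n\rfloor$ symbols and inserting the other $L$ strings $v_j$. This takes at most $\gamma n$ insertions, which contradicts list-decodability. Hence $|C|\le L|\Sigma|^m$, and the rate bound follows.
\end{proof}

\subsection{Analysis of Random Subcodes}

\begin{proof}[Proof of the second part of Theorem~\ref{thm:singleton}]
Let $\eta>0$ be small, put $\gamma'=\gamma+\eta$ and $\delta'=\delta+\eta$, and take $\ell$ from Lemma~\ref{lem:index}. Let $q$ be a large prime power. By the Gilbert--Varshamov bound, for all large $n$ there is a linear code $C_0\subseteq\F_q^n$ of rate at least $1-\delta'-\eta$ and distance greater than $\delta'n$.

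Apply Lemma~\ref{lem:count} with $N=L+1$. At most $(\ell+2)^{Nn}q^{\gamma'n}$ tuples are $(\gamma',\delta')$-admissible. Let $G_1=C_0$, and let $G_2$ be cyclic of order $\lceil q^{(\gamma'/L+\eta)n}\rceil$. Let $\cD$ consist of the admissible tuples, with all $G_2$-components zero. For large $q$, Lemma~\ref{lem:LLL} gives a function $g:C_0\to G_2$ such that no fiber of $g$ contains $L+1$ words that are $(\gamma',\delta')$-consistent with one $\ell$-list word.

The largest fiber has rate at least $1-\delta-\gamma/L-5\eta$. Indexing it as in Lemma~\ref{lem:index} costs at most $\eta$ in rate when $q$ is large, and gives a $(\gamma,\delta,L)$-list-decodable code.
\end{proof}

\end{document}
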